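\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}}

\begin{document}

\title[The Grafakos--Stefanov condition]{The sharp $L^p$ range for rough singular integrals in the plane under the Grafakos--Stefanov condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Rough singular integrals, Grafakos--Stefanov condition, Fourier multipliers, reverse square function estimates}

\begin{abstract}
We find the critical exponent for homogeneous singular integrals on $\R^2$ whose angular part satisfies the logarithmic condition of Grafakos and Stefanov with parameter $\alpha>0$. It equals $2(1+\alpha)/(1-\alpha)$ for $\alpha\le 1/3$ and $3(1+\alpha)$ for $\alpha\ge 1/3$, both for the operator and for its maximal truncation. Boundedness was previously known below $2(1+\alpha)$. We also show that $2(1+\alpha)$ is the best exponent valid in all dimensions. The main step is an $L^4$ reverse square function estimate for thin, separated sectors.
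\end{abstract}

\maketitle

\section{\textbf{Introduction}}

This paper determines, up to its endpoints, the range of $L^p$ boundedness for planar singular integrals of Grafakos--Stefanov type. We normalize the Fourier transform by $\widehat f(\xi):=\int_{\R^d}f(x)e^{-2\pi i\langle x,\xi\rangle}dx$ and write $m(D)f:=(m\widehat f)^{\vee}$. The norm of $m(D)$ on $L^p(\R^d)$ is denoted by $\Vert m\Vert_{M_p}$, and $\xi':=\xi/|\xi|$.

Let $d\ge 2$ and let $\Omega\in L^1(\Sp^{d-1})$ be a complex valued function of mean zero. For a Schwartz function $f$ put
\[
T_\Omega^{\epsilon}f(x):=\int_{|y|>\epsilon}\frac{\Omega(y')}{|y|^d}f(x-y)\,dy,\qquad
T_\Omega f:=\lim_{\epsilon\to0}T^\epsilon_\Omega f,\qquad
T^*_\Omega f:=\sup_{\epsilon>0}|T_\Omega^\epsilon f|.
\]
Calder\'on and Zygmund \cite{CZ} showed that these operators are bounded on $L^p$, $1<p<\infty$, if $\Omega$ is odd or belongs to $L\log L$. For even $\Omega$ the multiplier of $T_\Omega$ is
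\begin{equation}\label{mult}
m_\Omega(\xi)=\int_{\Sp^{d-1}}\Omega(\theta)\log\frac{1}{|\langle\xi',\theta\rangle|}\,d\theta .
\end{equation}
This formula led Grafakos and Stefanov \cite{GS} to the class $G_\alpha(\Sp^{d-1})$, $\alpha>0$, of mean zero functions with
\begin{equation}\label{gs}
\Vert\Omega\Vert_{G_\alpha}:=\sup_{\xi\in\Sp^{d-1}}\int_{\Sp^{d-1}}|\Omega(\theta)|\Big(\log\frac{e}{|\langle\xi,\theta\rangle|}\Big)^{1+\alpha}d\theta<\infty .
\end{equation}
They proved that $T_\Omega$ is then bounded for $\frac{2+\alpha}{1+\alpha}<p<2+\alpha$, obtained a smaller range for $T^*_\Omega$ when $\alpha>1$, and raised the question of sharpness. Fan, Guo, and Pan \cite{FGP} enlarged the range for $T_\Omega$ to
\begin{equation}\label{fgp}
\Big|\frac1p-\frac12\Big|<\frac{\alpha}{2(1+\alpha)},
\end{equation}
and the range for $T_\Omega^*$ to $\frac{1+2\alpha}{2\alpha}<p<1+2\alpha$. In the other direction, Grafakos, Honz\'ik, and Ryabogin \cite{GHR} showed that $T_\Omega$ may be unbounded if $|1/p-1/2|>\frac{\alpha}{1+\alpha}$. Honz\'ik \cite{Ho} showed the same in the plane for $|1/p-1/2|>\frac{1+3\alpha}{6(1+\alpha)}$, which is stronger when $\alpha>1/3$. To our knowledge (\ref{fgp}) has not been improved since, so that an interval of exponents has remained undecided for every $\alpha>0$. For $\alpha\ge1/3$ it contains $2(1+\alpha)<p<3(1+\alpha)$.\\

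Our aim is to close this gap for $d=2$. It turns out that the two counterexamples together give the true threshold, and that (\ref{fgp}) is never sharp in the plane. In high dimensions the opposite happens: (\ref{fgp}) becomes sharp as $d\to\infty$.

Our argument has parallels with the approach to multipliers in Park's paper \cite{Park}, which continues the work of Baernstein and Sawyer \cite{BS} and Seeger \cite{Se} on Herz space conditions. There the kernel of each Littlewood--Paley piece is sorted by its distance from the origin, measured in wavelengths, and boundedness is decided by the decay of the distant contributions. Sharpness is shown with multipliers that translate each frequency block by its own vector. We use the second device in one of our examples. The first resembles our formula $m_\Omega=\int_0^\infty m_s\,ds$, where $m_s$ acts at a distance of about $e^s$ wavelengths; for rough kernels this is a continuous version of the decomposition of Duoandikoetxea and Rubio de Francia \cite{DR}. The theorems of \cite{Park} do not apply as they stand, because (\ref{gs}) controls the supremum of $m_s$ and not a Herz norm of its kernel. Interpolation with that supremum gives $\Vert m_s\Vert_{M_4}\lesssim s^{-(1+\alpha)/2+\epsilon}$, which corresponds to (\ref{fgp}). The new estimate is
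\[
\Vert m_s\Vert_{M_4}\lesssim s^{-3(1+\alpha)/4+\epsilon},\qquad s\geq 1,\quad d=2,
\]
and it comes from a reverse square function inequality for thin sectors.\\

Sections \ref{positive} and \ref{negative} state the positive and the negative results, and Section \ref{reverse} states the square function inequality. After recalling some tools in Section \ref{prelim}, we give the proofs, in the same order, in Sections \ref{proofpos}, \ref{proofneg}, and \ref{proofrev}.

\section{\textbf{Boundedness theorems}}\label{positive}

For $d\ge2$ and $\alpha>0$ let
\[
\gamma_d(\alpha):=\min\Big\{\frac{\alpha}{1+\alpha},\ \frac12-\frac{d-1}{(2d-1)(1+\alpha)}\Big\}.
\]
In particular $\gamma_2(\alpha)=\min\big\{\frac{\alpha}{1+\alpha},\frac{1+3\alpha}{6(1+\alpha)}\big\}$.

\begin{theorem}\label{main}
Suppose $\alpha>0$, $\Omega\in G_\alpha(\Sp^1)$, and $|1/p-1/2|<\gamma_2(\alpha)$. Then for all Schwartz functions $f$ on $\R^2$
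\begin{equation}\label{mainest}
\Vert T_\Omega f\Vert_{L^p}\le\Vert T^*_\Omega f\Vert_{L^p}\lesssim\Vert\Omega\Vert_{G_\alpha}\Vert f\Vert_{L^p},
\end{equation}
with a constant depending only on $p$ and $\alpha$.
\end{theorem}

\begin{remark}
The hypothesis on $p$ reads $p_\alpha'<p<p_\alpha$, where
\[
p_\alpha=\frac{2(1+\alpha)}{1-\alpha}\quad\text{if }\alpha\le\frac13,\qquad p_\alpha=3(1+\alpha)\quad\text{if }\alpha\ge\frac13 .
\]
For $\alpha=1$, say, this is $6/5<p<6$, whereas \cite{FGP} gives $4/3<p<4$ for $T_\Omega$ and $3/2<p<3$ for $T_\Omega^*$.
\end{remark}

The elementary part of the proof works in every dimension, and it gives the maximal version of the theorem of \cite{FGP} in the full range (\ref{fgp}).

\begin{theorem}\label{alld}
Suppose $d\ge2$, $\alpha>0$, and $\Omega\in G_\alpha(\Sp^{d-1})$. If $p$ satisfies $(\ref{fgp})$, then $(\ref{mainest})$ holds on $\R^d$.
\end{theorem}

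\section{\textbf{Negative results}}\label{negative}

\begin{theorem}\label{sharp}
Suppose $d\ge2$ and $\alpha>0$. There is an even $\Omega\in G_\alpha(\Sp^{d-1})$ such that $T_\Omega$ is unbounded on $L^p(\R^d)$ for every $1<p<\infty$ with $|1/p-1/2|>\gamma_d(\alpha)$.
\end{theorem}

\begin{remark}
For $d=2$ this shows that Theorem \ref{main} is sharp. That case is due to \cite{GHR} and \cite{Ho}, and the first entry of the minimum is due to \cite{GHR} in all dimensions. The new part is the second entry for $d\ge3$. It gives $\gamma_d(\alpha)<\gamma_2(\alpha)$ when $\alpha>1/(2d-1)$, so Theorem \ref{main} fails in $\R^d$ for these $\alpha$. Moreover $\gamma_d(\alpha)\to\frac{\alpha}{2(1+\alpha)}$ as $d\to\infty$. Hence (\ref{fgp}) is the largest open range that is valid in all dimensions, for $T_\Omega$ as well as for $T_\Omega^*$.
\end{remark}

\begin{remark}
We do not decide the endpoints $p=p_\alpha,p_\alpha'$ in the plane, nor the critical exponent in a fixed dimension $d\ge3$.
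\end{remark}

\section{\textbf{A reverse square function estimate for thin sectors}}\label{reverse}

Given integers $N\ge2$ and $\kappa\ge\max(N,100)$, we set
\[
A:=\lceil 2\log_2N\rceil+1 .
\]

\begin{theorem}\label{rsf}
Let $a_1<a_2<\cdots$ be at most $N$ points of $[-1,1]$ with $a_{j+1}-a_j\ge1/\kappa$. Suppose that $h_j\in L^2\cap L^4(\R^2)$ and that $\widehat{h_j}$ is supported in
\[
\big\{\xi:\ |\xi_2-a_j\xi_1|\le\kappa^{-A-3}|\xi_1|\big\}.
\]
Then, with an absolute constant,
\begin{equation}\label{rsfest}
\Big\Vert\sum_jh_j\Big\Vert_{L^4}\lesssim N^{1/4}(\log N)^{5/2}\Big\Vert\Big(\sum_j|h_j|^2\Big)^{1/2}\Big\Vert_{L^4}.
\end{equation}
\end{theorem}

\begin{remark}
The power $N^{1/4}$ is attained when $h_j$ is $e^{2\pi i(x_1+jx_2/N)}$ times a very wide bump. The sectors must be thin compared with their separation. Indeed, for $N$ adjacent sectors, wave packets through the origin force a constant $N^{1/2}(\log N)^{-1/4}$, which is nearly the Cauchy--Schwarz bound. It matters that the constant in (\ref{rsfest}) is independent of $\kappa$, since $\log\kappa$ will be a power of $N$.
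\end{remark}

\begin{remark}
The proof groups consecutive sectors and uses the fact that different groups span disjoint cones. This is the geometric observation behind Solymosi's sum-product theorem \cite{So}, applied to groups of lines as in Konyagin and Shkredov \cite{KS}. It leads to the bound (\ref{st}) below, which has the shape of the Szemer\'edi--Trotter theorem \cite{ST}, although no incidence theorem is used. A different Fourier analytic method for such bounds is due to Guth, Solomon, and Wang \cite{GSW}.
\end{remark}

\section{\textbf{Preliminary}}\label{prelim}

Throughout, $\beta:=1+\alpha$, and $\chi_E$ is the characteristic function of $E$. We write $\mathcal M$ for the Hardy--Littlewood maximal operator and $\mathcal M_\theta$ for its one dimensional version along $\theta\in\Sp^{d-1}$. Both are bounded on $L^p$ for $p>1$, uniformly in $\theta$.

\subsection{Conical multipliers}
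Fix a smooth even function $0\le\varphi\le1$ on $\R$ which equals $1$ on $[-1,1]$ and vanishes outside $[-3/2,3/2]$. Let $P_{s,\theta}$ be the operator with multiplier $\varphi(e^s\langle\xi',\theta\rangle)$. Then
\begin{equation}\label{marc}
\sup_{s,\theta}\Vert P_{s,\theta}\Vert_{L^q\to L^q}<\infty,\qquad 1<q<\infty .
\end{equation}
To see this, rotate $\theta$ to the first coordinate vector. Each operator $\xi_k\partial_k$ multiplies $e^s\xi_1/|\xi|$ by a function that is smooth away from the origin, homogeneous of degree zero, and independent of $s$. So the Marcinkiewicz multiplier theorem applies uniformly in $s$.

The next result extends an estimate of C\'ordoba \cite{Co} to arbitrary directions.

\begin{lemma}[{\cite[Theorem A]{ADHPR}}]\label{cones}
Let $N\geq 2$ and let $\{\tau\}$ be at most $N$ disjoint arcs of $\Sp^1$. Let $\zeta_\tau$ be a smooth bump adapted to $\tau$, supported in $\tau$ and equal to $1$ on its middle half, and let $C_\tau$ have multiplier $\zeta_\tau(\xi')$. Then for $2\le p<4$
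\[
\Big\Vert\Big(\sum_\tau|C_\tau f|^2\Big)^{1/2}\Big\Vert_{L^p(\R^2)}\lesssim_p(\log N)^{1/2-1/p}\Vert f\Vert_{L^p(\R^2)}.
\]
\end{lemma}

For $d=2$ and large $s$, the multiplier of $P_{s,\theta}$ is a sum of two such bumps. They belong to the arcs of length $4e^{-s}$ centered at the unit vectors orthogonal to $\theta$. Take at most $N$ directions $\theta_j$ for which these arcs are disjoint. By (\ref{marc}) the corresponding square function has norm $O(N^{1/2})$ on $L^8$. Interpolating with Lemma \ref{cones} for $p$ close to $4$, we obtain for every $\epsilon>0$
\begin{equation}\label{sq4}
\Big\Vert\Big(\sum_j|P_{s,\theta_j}f|^2\Big)^{1/2}\Big\Vert_{L^4}\lesssim_\epsilon N^\epsilon\Vert f\Vert_{L^4}.
\end{equation}

\subsection{Rough projections}
For $b<b'$ the characteristic function of the double cone $\Gamma=\{b\le\xi_2/\xi_1\le b'\}$ agrees almost everywhere with $\frac12\big(1-\operatorname{sgn}(\xi_2-b\xi_1)\operatorname{sgn}(\xi_2-b'\xi_1)\big)$. The bound $O(q)$ for the Hilbert transform on $L^q$ therefore gives
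\begin{equation}\label{cone}
\Vert\chi_\Gamma\Vert_{M_q}\lesssim q^2,\qquad 2\le q<\infty .
\end{equation}
Let $\Delta_n$ be the Fourier projection to $\{\kappa^n\le|\xi_1|<\kappa^{n+1}\}$. The Marcinkiewicz theorem and randomization show that, uniformly in $\kappa\ge2$,
\begin{equation}\label{lp}
\Big\Vert\Big(\sum_{j}\sum_{n\in\Z}|\Delta_nf_j|^2\Big)^{1/2}\Big\Vert_{L^4}\approx\Big\Vert\Big(\sum_j|f_j|^2\Big)^{1/2}\Big\Vert_{L^4}.
\end{equation}

\subsection{Transference}
Write $e_k(x):=e^{2\pi i\langle k,x\rangle}$ for $k\in\Z^d$. Suppose $m$ is homogeneous of degree zero and continuous away from the origin. For $g\in L^\infty(\T^d)$ of mean zero let $m(D)g:=\sum_{k\ne0}m(k)\widehat g(k)e_k$. By de Leeuw's theorem \cite{dL} (see \cite[Section 4.3]{Gr}),
\begin{equation}\label{transfer}
\Vert m(D)g\Vert_{L^p(\T^d)}\le\Vert m\Vert_{M_p}\Vert g\Vert_{L^p(\T^d)},\qquad 1<p<\infty .
\end{equation}

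\section{\textbf{Proof of Theorems \ref{main} and \ref{alld}}}\label{proofpos}

The odd part of $\Omega$ is covered by the method of rotations \cite{CZ}. We may thus assume that $\Omega$ is even and $\Vert\Omega\Vert_{G_\alpha}=1$, so that $\Vert\Omega\Vert_{L^1}\le1$. For $s\in\R$ define
\[
m_s(\xi):=\int_{\Sp^{d-1}}\Omega(\theta)\varphi\big(e^s\langle\xi',\theta\rangle\big)\,d\theta .
\]
Since $\Omega$ has mean zero, $m_s=0$ for $s\le0$. For $s>0$, (\ref{gs}) and (\ref{marc}) give
\begin{equation}\label{trivial}
\Vert m_s\Vert_{M_2}\lesssim(1+s)^{-\beta},\qquad \Vert m_s\Vert_{M_q}\lesssim_q1,\quad 1<q<\infty .
\end{equation}
Both theorems will follow from two lemmas.

\begin{lemma}\label{shell}
For $1<p<\infty$ and Schwartz functions $f$
\[
\Vert T_\Omega^*f\Vert_{L^p}\lesssim\Big(1+\int_0^\infty\Vert m_s\Vert_{M_p}\,ds\Big)\Vert f\Vert_{L^p}.
\]
\end{lemma}

\begin{proof}
For $t,\epsilon>0$ let
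\[
V_tf(x):=\int_{\Sp^{d-1}}\Omega(\theta)\int_\R f(x-r\theta)\,\frac1t\varphi^\vee\Big(\frac rt\Big)dr\,d\theta,
\qquad R_\epsilon f:=\int_0^\infty\varphi\Big(\frac\epsilon t\Big)V_tf\,\frac{dt}{t}.
\]
The resulting triple integral converges absolutely, and Fubini's theorem yields
\[
R_\epsilon f(x)=\int_{\Sp^{d-1}}\Omega(\theta)\int_\R f(x-r\theta)\,\frac1\epsilon k\Big(\frac r\epsilon\Big)dr\,d\theta,
\qquad k(r):=\int_0^\infty\varphi(u)\varphi^\vee(ru)\,du .
\]
Since $\Omega$ is even, $T_\Omega^\epsilon f$ is given by the same formula with $k$ replaced by $k_0(r):=(2|r|)^{-1}\chi_{\{|r|>1\}}$. We have $\int_0^\infty\varphi^\vee(ru)\,du=(2|r|)^{-1}$ and $\varphi=1$ on $[0,1]$, whence $|k(r)-k_0(r)|\lesssim(1+|r|)^{-2}$. Consequently
\[
|T_\Omega^\epsilon f-R_\epsilon f|\lesssim\int_{\Sp^{d-1}}|\Omega(\theta)|\,\mathcal M_\theta f\,d\theta .
\]
The multiplier of $V_t$ is $m_{\log(t|\xi|)}(\xi)$. The first bound in (\ref{trivial}) allows us to integrate in $t$ on the Fourier side and to substitute $t=e^s/|\xi|$. This gives
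\[
R_\epsilon f=\int_0^\infty\varphi\big(\epsilon e^{-s}|D|\big)\,m_s(D)f\,ds .
\]
As $\varphi(|\cdot|)$ is a Schwartz function on $\R^d$, it follows that
\[
T_\Omega^*f\lesssim\int_{\Sp^{d-1}}|\Omega(\theta)|\,\mathcal M_\theta f\,d\theta+\int_0^\infty\mathcal M\big(m_s(D)f\big)\,ds .
\]
Now apply Minkowski's inequality.
\end{proof}

\begin{lemma}\label{four}
If $d=2$, then $\Vert m_s\Vert_{M_4}\lesssim_{\alpha,\epsilon}(1+s)^{-3\beta/4+\epsilon}$ for all $s,\epsilon>0$.
\end{lemma}

\begin{proof}
By (\ref{trivial}) we may take $s$ large in terms of $\alpha$. Neither the parity nor the cancellation of $\Omega$ will be used. After cutting the circle into four arcs and rotating, we may therefore assume that $\Omega$ is supported on the directions $\theta(\omega):=(-\sin\omega,\cos\omega)$ with $|\omega|\le\pi/4$. Put
\[
\kappa:=\big\lceil e^{s/(\log s)^2}\big\rceil,\qquad \mu:=(\log\kappa)^{-\beta},\qquad N:=\lceil1/\mu\rceil .
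\]
Then $2\le N\le s^\beta$ and $\kappa\ge\max(N,100)$. Moreover $(A+3)\log\kappa\lesssim_\alpha s/\log s$, and so
\begin{equation}\label{room}
5e^{-s}\le\kappa^{-A-3}.
\end{equation}
If $I$ is an arc of length at most $1/\kappa$, then (\ref{gs}), with $\xi$ orthogonal to a point of $I$, gives
\begin{equation}\label{arc}
\int_I|\Omega|\le\big(\log(e\kappa)\big)^{-\beta}<\mu .
\end{equation}

For $0<t<\Vert\Omega\Vert_{L^1}$ let $\omega(t)$ be the least $\omega$ with $\int_{-\pi/4}^{\omega}|\Omega(\theta(u))|\,du=t$. The map $t\mapsto\theta(\omega(t))$ carries Lebesgue measure to $|\Omega|\,d\theta$. Hence
\begin{equation}\label{quant}
m_s(D)f=\int_0^\mu\sum_jc_j(t)P_{s,\theta_j(t)}f\,dt,\qquad \theta_j(t):=\theta\big(\omega(t+j\mu)\big).
\end{equation}
Here $|c_j(t)|\le1$, and $j$ runs over the at most $N$ integers $j\ge0$ with $t+j\mu<\Vert\Omega\Vert_{L^1}$.

Fix $t$. The arc between $\theta_j(t)$ and $\theta_{j+1}(t)$ carries mass $\mu$, so by (\ref{arc}) it is longer than $1/\kappa$. The slopes $a_j:=\tan\omega(t+j\mu)\in[-1,1]$ are thus $1/\kappa$-separated. The multiplier of $P_{s,\theta_j(t)}$ is supported where $|\xi_2-a_j\xi_1|\le5e^{-s}|\xi_1|$. In view of (\ref{room}), both Theorem \ref{rsf} and (\ref{sq4}) apply, and the integrand in (\ref{quant}) has $L^4$ norm $\lesssim_\epsilon N^{1/4+\epsilon}\Vert f\Vert_{L^4}$. Therefore
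\[
\Vert m_s\Vert_{M_4}\lesssim_\epsilon\mu N^{1/4+\epsilon}\lesssim\mu^{3/4-\epsilon}.
\]
Since $\mu\approx s^{-\beta}(\log s)^{2\beta}$ and $\epsilon$ is arbitrary, the lemma follows.
\end{proof}

By Lemma \ref{shell} it remains to show that $\int_0^\infty\Vert m_s\Vert_{M_p}ds\lesssim1$. As $\Vert m_s\Vert_{M_p}=\Vert m_s\Vert_{M_{p'}}$, we may assume $p\ge2$.

\subsection{Proof of Theorem \ref{main}}

\subsubsection{The case $2\le p\le4$}
Interpolation between the $M_2$ bound in (\ref{trivial}) and Lemma \ref{four} gives
\[
\Vert m_s\Vert_{M_p}\lesssim_\epsilon(1+s)^{-\beta(1/2+1/p)+\epsilon}.
\]
The hypothesis $1/2-1/p<\alpha/\beta$ says exactly that $\beta(1/2+1/p)>1$.

\subsubsection{The case $4<p<\infty$}
We interpolate between Lemma \ref{four} and the $M_q$ bound in (\ref{trivial}), with $q$ large, and obtain
\[
\Vert m_s\Vert_{M_p}\lesssim_\epsilon(1+s)^{-3\beta/p+\epsilon}.
\]
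The hypothesis $1/2-1/p<1/2-1/(3\beta)$ says that $3\beta/p>1$. \qed

\subsection{Proof of Theorem \ref{alld}}
The two bounds in (\ref{trivial}) give $\Vert m_s\Vert_{M_p}\lesssim_\epsilon(1+s)^{-2\beta/p+\epsilon}$, and (\ref{fgp}) means $p<2\beta$. \qed

\section{\textbf{Proof of Theorem \ref{sharp}}}\label{proofneg}

\subsection{Construction of a kernel}
Let $N$ be a large prime. For $0\le t<N$ let $v_t\in\{0,\dots,N-1\}^d$ be the reduction of $(1,t,\dots,t^{d-1})$ modulo $N$, and let $\theta_t:=v_t/|v_t|$. This way of placing lattice points in general position goes back to Erd\H os; see \cite{Ro}. By Vandermonde's formula, any $d$ of the $v_t$ have a nonzero integer determinant. Any $d$ of the $\theta_t$ therefore have determinant $\gtrsim N^{-d}$ in absolute value. Thus there is $c_d>0$ such that for every unit vector $\xi$
\begin{equation}\label{genpos}
\#\big\{t:\ |\langle\xi,\theta_t\rangle|\le c_dN^{-d}\big\}\le d-1 .
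\end{equation}

For small $\rho>0$ let $\nu_{t,\rho}$ be the characteristic function of the two caps of radius $\rho$ about $\pm\theta_t$, normalized to have integral $1$. For every unit vector $\xi$ and $u>0$, the integral of $\nu_{t,\rho}$ over $\{|\langle\xi,\theta\rangle|\le u\rho\}$ is $O(u)$. It follows that
\begin{equation}\label{cap1}
\int\nu_{t,\rho}(\theta)\Big(\log\frac e{|\langle\xi,\theta\rangle|}\Big)^\beta d\theta\lesssim\Big(\log\frac1\rho\Big)^\beta,
\end{equation}
and that
\begin{equation}\label{cap2}
\int\nu_{t,\rho}(\theta)\log\frac1{|\langle\xi,\theta\rangle|}\,d\theta=\log\frac1\rho+O(1)\qquad\text{if }\xi\perp\theta_t .
\end{equation}
By symmetry the left side of (\ref{cap2}) depends only on $\rho$ and $d$.

Now put $R:=N^{1/\beta}$ and $\rho:=e^{-R}$, so that $\rho$ decays faster than any power of $N$. Given unimodular numbers $\varepsilon_t$, define
\[
\Omega:=\frac1N\sum_{t=0}^{N-1}\varepsilon_t\big(\nu_{t,\rho^2}-\nu_{t,\rho}\big).
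\]
This function is even, bounded, and of mean zero. We use (\ref{cap1}) for the indices counted in (\ref{genpos}). On the other caps $|\langle\xi,\theta\rangle|\gtrsim N^{-d}$. Hence
\begin{equation}\label{gsnorm}
\Vert m_\Omega\Vert_{L^\infty}\le\Vert\Omega\Vert_{G_\alpha}\lesssim R^\beta/N+(\log N)^\beta\lesssim(\log N)^\beta .
\end{equation}

Since $\Omega$ is bounded, $m_\Omega$ is continuous away from the origin, and (\ref{transfer}) is available. Let $k\in\Z^d$ and $0<|k|\le\rho^{-1/2}$. If $\langle k,v_t\rangle\ne0$, then $|\langle k',\theta_t\rangle|\gtrsim\rho^{1/2}/N$, so $\log|\langle k',\theta\rangle|$ varies by $O(N\rho^{1/2})$ on the support of $\nu_{t,\rho}$. If $\langle k,v_t\rangle=0$, we apply (\ref{cap2}). By (\ref{mult}) there is thus a number $R'=R+O(1)$, independent of $k$, such that
\begin{equation}\label{lattice}
m_\Omega(k)=\frac{R'}{N}\sigma(k)+O(N\rho^{1/2}),\qquad \sigma(k):=\sum_{t:\,\langle k,v_t\rangle=0}\varepsilon_t .
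\end{equation}
Let $2<p<\infty$. We make two choices of $\varepsilon_t$.

\subsection{The case $1/2-1/p>\alpha/\beta$}
Here we use translations depending on the frequency block, as in the examples of \cite{Park}. For $k_t:=(-t,1,0,\dots,0)$ we have $\langle k_t,v_{t'}\rangle=t'-t$, and so $\sigma(k_t)=\varepsilon_t$. Let $n:=\lfloor\sqrt N\rfloor$. Take $\varepsilon_{a+nb}:=e^{-2\pi iab/n}$ for $0\le a,b<n$, and $\varepsilon_t:=1$ for $t\ge n^2$. With $\mathfrak D(u):=\sum_{a=0}^{n-1}e^{-2\pi iau}$, let
\[
g(x):=\sum_{t<n^2}\overline{\varepsilon_t}\,e_{k_t}(x)=e^{2\pi ix_2}\sum_{b=0}^{n-1}e^{-2\pi inbx_1}\,\mathfrak D(x_1-b/n).
\]
The $n$ Dirichlet kernels are centered at $1/n$-separated points, whence $\Vert g\Vert_{L^\infty}\lesssim n\log n$. The multiplier moves them all to the origin, since (\ref{lattice}) gives
\[
m_\Omega(D)g=\frac{R'}{N}\sum_{t<n^2}e_{k_t}+O(N^2\rho^{1/2}).
\]
This has $L^p(\T^d)$ norm $\gtrsim RN^{-1/p}$. By (\ref{transfer}),
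\begin{equation}\label{low1}
\Vert m_\Omega\Vert_{M_p}\gtrsim N^{\frac1\beta-\frac12-\frac1p}(\log N)^{-1},
\end{equation}
and the power of $N$ is positive.

\subsection{The case $p>\frac{2d-1}{d-1}\beta$}
Take all $\varepsilon_t=1$. Write $x=(x_1,\bar x)$ and $v_t=(1,\bar v_t)$, and define $\eta$ by $(4\eta)^{d-1}=1/(2N)$. The tube
\[
U_t:=\big\{x\in\T^d:\ \bar x-x_1\bar v_t\in[-2\eta,2\eta]^{d-1}+\Z^{d-1}\big\}
\]
has measure $1/(2N)$ and is invariant under translation along $v_t$. Every $U_t$ contains the box
\[
B:=[-\eta/N,\eta/N]\times[-\eta,\eta]^{d-1},\qquad |B|\approx N^{-\frac{2d-1}{d-1}}.
\]
Let $U:=\bigcup_tU_t$ and $g:=\chi_U-|U|$. Then $|g|\le1$, and $g\ge1/2$ on $U$. Therefore
\[
\sum_{k\neq 0}\sigma(k)\widehat g(k)e_k(x)=\sum_t\int_0^1g(x+uv_t)\,du\ge\frac N2\qquad\text{for a.e. }x\in B .
\]
We compare $m_\Omega(k)$ with $R'\sigma(k)/N$. For $|k|\le\rho^{-1/2}$ we use (\ref{lattice}). For larger $k$ both quantities are $O(N)$, while the bound $|\widehat{\chi_B}(k)|\le\prod_l\min(1,|k_l|^{-1})$ gives $\sum_{|k|>\rho^{-1/2}}|\widehat{\chi_B}(k)|^2\lesssim\rho^{1/2}$. Parseval's identity now shows that
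\[
\Big|\int_Bm_\Omega(D)g\Big|\ge\frac{R'}2|B|-O(N\rho^{1/4})\gtrsim R|B| .
\]
By H\"older's inequality and (\ref{transfer}),
\begin{equation}\label{low2}
\Vert m_\Omega\Vert_{M_p}\gtrsim R|B|^{1/p}\approx N^{\frac1\beta-\frac{2d-1}{(d-1)p}},
\end{equation}
and again the power of $N$ is positive.

\subsection{Passage to a single kernel}
Suppose $1/2-1/p>\gamma_d(\alpha)$, so that one of the two cases occurs. Let $X$ be the Banach space of even elements of $G_\alpha(\Sp^{d-1})$. By (\ref{gsnorm}), (\ref{low1}), and (\ref{low2}), the quantity $\Vert m_\Omega\Vert_{M_p}$ is unbounded on the unit ball of $X$. It is the supremum of $|\langle T_\Omega f,g\rangle|$ over Schwartz functions with $\Vert f\Vert_{L^p}=\Vert g\Vert_{L^{p'}}=1$, and each of these functionals is continuous on $X$. By the Banach--Steinhaus theorem, $\Vert m_\Omega\Vert_{M_p}=\infty$ on a dense $G_\delta$ subset of $X$. Choose $\Omega$ in the intersection of these sets over all rational $p$ in the range considered. Interpolation with $L^2$ excludes boundedness for the irrational $p$ in that range, and duality handles $p<2$. \qed

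\section{\textbf{Proof of Theorem \ref{rsf}}}\label{proofrev}

All implicit constants in this section are absolute. Put $\ell_j(x):=x_1+a_jx_2$. We first treat ridge functions $w_j\circ\ell_j$, whose profiles $w_j$ can be cut up freely without changing their direction.

Fix a Schwartz function $\phi$ on $\R$ with $\widehat\phi=1$ on $[-1/4,1/4]$ and $\widehat\phi=0$ outside $[-1/2,1/2]$, and let
\[
Hf(x):=f(x)-\int_\R\phi(t)f(x_1-t,x_2)\,dt .
\]
This operator is bounded on $L^q(\R\times J)$, uniformly in $1\le q\le\infty$ and in the interval $J$.

We call $E\subset\R$ \emph{$(\delta,\rho)$-thin} if $|E\cap I|\le\delta|I|$ for every interval $I$ with $|I|\ge\rho$. If $E$ has density at most $\delta/3$ in each interval of some grid of mesh $\rho$, then $E$ is $(\delta,\rho)$-thin. Suppose $E'$ is $(\delta,r/\kappa)$-thin, $J$ is an interval of length $r$, and $j\ne j'$. Then for every measurable $E$
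\begin{equation}\label{pair}
\int_{\R\times J}(\chi_E\circ\ell_j)(\chi_{E'}\circ\ell_{j'})
=\int_E\big|\{x_2\in J:\ t+(a_{j'}-a_j)x_2\in E'\}\big|\,dt\le\delta r|E|,
\end{equation}
because $t+(a_{j'}-a_j)J$ is an interval of length at least $r/\kappa$.

\subsection{Profiles supported on thin sets}

\begin{lemma}\label{core}
Let $r\ge\kappa^2$. Suppose that $E_j$ is $(\delta_j,r/\kappa)$-thin, $|E_j|\le\delta_jr$, and $|w_j|\le\chi_{E_j}$. Let $\Lambda:=\sum_j\delta_j$. Then for every interval $J$ of length $r$
\[
\int_{\R\times J}\Big|H\sum_jw_j\circ\ell_j\Big|^4\lesssim N(\log N)^2\,r^2(\Lambda+\Lambda^2).
\]
\end{lemma}

\begin{proof}
We may assume $\Lambda>0$. Fix a Schwartz function $\psi$ with $|\psi|\le1$, $|\psi|\gtrsim1$ on $[0,1]$, and $\widehat\psi$ supported in $[-1,1]$. If $J=[y,y+r]$, let $\psi_J(x_2):=\psi((x_2-y)/r)$ and
\[
g_j(x):=\psi_J(x_2)\,w_j(\ell_j(x)),\qquad F:=\sum_jHg_j=\psi_J\cdot H\sum_jw_j\circ\ell_j .
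\]
It suffices to estimate $\Vert F\Vert_{L^4(\R^2)}^4$. Since $\widehat{g_j}(\xi)=\widehat{w_j}(\xi_1)\widehat{\psi_J}(\xi_2-a_j\xi_1)$, the Fourier transform of $Hg_j$ is supported where $|\xi_1|\ge1/4$ and $|\xi_2-a_j\xi_1|\le1/r$. There
\begin{equation}\label{support}
|\xi_2/\xi_1-a_j|\le4/r<1/(3\kappa).
\end{equation}
In particular the functions $Hg_j$ are orthogonal, and
\begin{equation}\label{easy}
\Vert F\Vert_{L^2}^2\lesssim r^2\Lambda,\qquad \Vert F\Vert_{L^\infty}\lesssim N .
\end{equation}

Let $n\ge1$ be a real number. We divide the indices into blocks $\tau$ of consecutive integers, and call $\sum_{j\in\tau}\delta_j$ the weight of $\tau$. Going from left to right, we start a new block whenever the current block together with the next index has weight greater than $\Lambda/n$. Then each block is a singleton or has weight at most $\Lambda/n$. Two consecutive blocks have total weight greater than $\Lambda/n$, so there are at most $3n$ blocks.

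Let $S_\tau$ be the Fourier projection to the double cone
\[
\Big\{\xi:\ \min_{j\in\tau}a_j-\frac1{3\kappa}\le\frac{\xi_2}{\xi_1}\le\max_{j\in\tau}a_j+\frac1{3\kappa}\Big\}.
\]
These cones are disjoint. Put $\nu_\tau:=\sum_{j\in\tau}\chi_{E_j}\circ\ell_j$ and
\[
b_\tau:=\chi_{\{\nu_\tau\le1\}}\sum_{j\in\tau}g_j,\qquad c_\tau:=\chi_{\{\nu_\tau\ge2\}}\sum_{j\in\tau}g_j .
\]
By (\ref{support}), $S_\tau Hg_j=Hg_j$ for $j\in\tau$. Hence
\[
F=F_1+F_2,\qquad F_1:=\sum_\tau S_\tau Hb_\tau,\qquad F_2:=\sum_\tau S_\tau Hc_\tau .
\]

We estimate $F_1$ in $L^q$ with $q:=4\log_2N$. Since $|b_\tau|\le1$, we have $\Vert b_\tau\Vert_{L^q}^q\le\Vert b_\tau\Vert_{L^1}\lesssim r^2\Lambda$. The triangle inequality and (\ref{cone}) give
\[
\Vert F_1\Vert_{L^q}\le C_0\,nq^2(r^2\Lambda)^{1/q}
\]
with an absolute constant $C_0$.

We estimate $F_2$ in $L^2$. Note that $|c_\tau|^2\le2|\psi_J|^2\nu_\tau(\nu_\tau-1)$. Apply (\ref{pair}) on each interval $J+lr$, $l\in\Z$, and sum using the decay of $\psi$. By the disjointness of the cones,
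\[
\Vert F_2\Vert_{L^2}^2\lesssim\sum_\tau\Vert c_\tau\Vert_{L^2}^2\lesssim r^2\sum_\tau\sum_{\substack{j,j'\in\tau\\ j\ne j'}}\delta_j\delta_{j'}\le\frac{r^2\Lambda^2}{n}.
\]

Given $\lambda\ge4C_0q^2$, take $n=\lambda/(4C_0q^2)$. Since $2^{-q}=N^{-4}$, Chebyshev's inequality for $F_1$ and $F_2$ at height $\lambda/2$ yields
\begin{equation}\label{st}
\big|\{|F|>\lambda\}\big|\lesssim r^2\Big(\frac{\Lambda}{N^4}+\frac{q^2\Lambda^2}{\lambda^3}\Big).
\end{equation}
We integrate against $\lambda^3d\lambda$. By (\ref{easy}) only $\lambda\lesssim N$ contributes, and the range $\lambda<4C_0q^2$ contributes $O(q^4r^2\Lambda)$. Thus
\[
\Vert F\Vert_{L^4}^4\lesssim r^2\big(q^4\Lambda+q^2N\Lambda^2\big),
\]
which is enough because $q^2\lesssim N$.
\end{proof}

\subsection{Bounded profiles}
From now on $L:=\kappa^{A+1}$, and $\Sigma$ is any horizontal strip of height $L$. To remove the thinness hypothesis, we sort the points of each $E_j$ by the first scale at which its density stabilizes.

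\begin{lemma}\label{bounded}
Suppose $|E_j|<\infty$ and $|w_j|\le\chi_{E_j}$, and let $\nu:=\sum_j\chi_{E_j}\circ\ell_j$. Then
\[
\int_\Sigma\Big|H\sum_jw_j\circ\ell_j\Big|^4\lesssim N(\log N)^6\int_\Sigma\nu^2 .
\]
\end{lemma}

\begin{proof}
For $1\le k\le A$ let $\mathcal D_k$ be the grid of intervals $[l\kappa^k,(l+1)\kappa^k)$, $l\in\Z$. These grids are nested. Let $\delta_{j,k}(t)$ be the density of $E_j$ in the interval of $\mathcal D_k$ containing $t$. For $1\le k<A$ let $E_j^k$ be the set of $t\in E_j$ for which $k$ is the least index with
\[
\delta_{j,k}(t)\le2\delta_{j,k+1}(t),
\]
and let $E_j^A$ be the rest of $E_j$. Put $W^k:=\sum_j(w_j\chi_{E_j^k})\circ\ell_j$. Since $A\lesssim\log N$, it suffices to prove for each $k$ that
\begin{equation}\label{goal}
\int_\Sigma|HW^k|^4\lesssim N(\log N)^2\int_\Sigma\nu^2 .
\end{equation}
We shall use that $\nu$ is integer valued, so that $\nu\le\nu^2$.

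\medskip
\noindent\emph{The case $k=A$.}
On $E_j^A$ the density drops by a factor of more than $2$ at each step, and so $\delta_{j,A}\le2^{1-A}\le N^{-2}$ there. Hence $E_j^A$ is $(3N^{-2},L/\kappa)$-thin. The function $\nu_A:=\sum_j\chi_{E_j^A}\circ\ell_j$ takes values in $\{0,\dots,N\}$, and therefore
\[
|W^A|^4\le\nu_A^4\le\nu_A+2N^2\nu_A(\nu_A-1).
\]
By (\ref{pair}),
\[
\int_\Sigma\nu_A(\nu_A-1)\le\frac3N\sum_jL|E_j|=\frac3N\int_\Sigma\nu .
\]
Thus $\int_\Sigma|W^A|^4\lesssim N\int_\Sigma\nu$, and (\ref{goal}) follows.

\medskip
\noindent\emph{The case $k<A$.}
Let $r:=\kappa^{k+1}$ and tile $\Sigma$ by squares $Q=I\times J$ of side $r$. Fix such a square. Let $I_j$ be the union of the intervals of $\mathcal D_{k+1}$ that meet the $r$-neighborhood of $\ell_j(Q)$, and set
\[
\delta_j:=\frac{6|E_j\cap I_j|}{r},\qquad \Lambda_Q:=\sum_j\delta_j,\qquad W_Q:=\sum_j\big(w_j\chi_{E_j^k\cap I_j}\big)\circ\ell_j .
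\]
If $I'\in\mathcal D_k$ meets $E_j^k\cap I_j$, then the interval $I''\in\mathcal D_{k+1}$ containing $I'$ lies in $I_j$. The definition of $E_j^k$ gives
\[
\frac{|E_j\cap I'|}{|I'|}\le\frac{2|E_j\cap I''|}{r}\le\frac{\delta_j}3 .
\]
So $E_j^k\cap I_j$ is $(\delta_j,r/\kappa)$-thin, and its measure is at most $\delta_jr$. Lemma \ref{core} now shows that
\[
\int_Q|HW_Q|^4\lesssim N(\log N)^2\,r^2(\Lambda_Q+\Lambda_Q^2).
\]
Let $Q^*:=7I\times J$, where $7I$ is the concentric dilate. The set $I_j$ lies within distance $3r$ of the image under $\ell_j$ of the center of $Q$. Hence $I_j\subset\ell_j(7I\times\{x_2\})$ for every $x_2\in J$, and so $r^2\Lambda_Q\le6\int_{Q^*}\nu$. By the Cauchy--Schwarz inequality, $r^2(\Lambda_Q+\Lambda_Q^2)\lesssim\int_{Q^*}\nu^2$. The rectangles $Q^*\subset\Sigma$ have bounded overlap, so $\sum_Q\int_Q|HW_Q|^4$ is bounded by the right side of (\ref{goal}).

It remains to control the part of $W^k$ that comes from outside. We have $W^k=W_Q$ on $3I\times J$, and $|W^k-W_Q|\le\nu$ everywhere. Thus for $x\in Q$
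\[
|H(W^k-W_Q)(x)|\le\int_{|t|\ge r}|\phi(t)|\,\nu(x_1-t,x_2)\,dt .
\]
The right side does not depend on $Q$. The integral of its fourth power over $\Sigma$ is $\lesssim r^{-4}\int_\Sigma\nu^4\le\int_\Sigma\nu^2$, since $\nu\le N\le r$. This proves (\ref{goal}).
\end{proof}

\subsection{General profiles}

\begin{lemma}\label{ridge}
Let $u_j\in L^4(\R)$, $U:=\sum_ju_j\circ\ell_j$, and $G:=\sum_j|u_j\circ\ell_j|^2$. Then
\[
\int_\Sigma|HU|^4\lesssim N(\log N)^{10}\int_\Sigma G^2 .
\]
\end{lemma}

\begin{proof}
For $l\in\Z$ let $E_{j,l}:=\{2^{l-1}<|u_j|\le2^l\}$ and
\[
U_l:=\sum_j(u_j\chi_{E_{j,l}})\circ\ell_j,\qquad \nu_l:=\sum_j\chi_{E_{j,l}}\circ\ell_j .
\]
Then $\sum_l2^{2l}\nu_l\le4G$, and hence $\sum_l2^{4l}\nu_l\le\sum_l2^{4l}\nu_l^2\le16G^2$. By Lemma \ref{bounded},
\begin{equation}\label{levels}
\sum_l\int_\Sigma|HU_l|^4\lesssim N(\log N)^6\int_\Sigma G^2 .
\end{equation}
Given $\lambda>0$, write $U=U^{low}+U^{mid}+U^{high}$ by summing $U_l$ over the three ranges
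\[
2^l\le c\lambda/N,\qquad c\lambda/N<2^l\le\lambda,\qquad 2^l>\lambda .
\]
We have $|U^{low}|\le c\lambda$, so $|HU^{low}|\le\lambda/3$ if $c$ is a small absolute constant. The middle range has $O(\log N)$ terms. Finally $|U^{high}|^2\le N\sum_{2^l>\lambda}2^{2l}\nu_l$. Chebyshev's inequality in $L^4$ and in $L^2$ gives
\[
\big|\{x\in\Sigma:|HU(x)|>\lambda\}\big|\lesssim\frac{(\log N)^3}{\lambda^4}\sum_{c\lambda/N<2^l\le\lambda}\int_\Sigma|HU_l|^4+\frac N{\lambda^2}\sum_{2^l>\lambda}2^{2l}\int_\Sigma\nu_l .
\]
Integrating against $\lambda^3d\lambda$, we find
\[
\int_\Sigma|HU|^4\lesssim(\log N)^4\sum_l\int_\Sigma|HU_l|^4+N\sum_l2^{4l}\int_\Sigma\nu_l ,
\]
and (\ref{levels}) completes the proof.
\end{proof}

\subsection{From ridge functions to sectors}
Let $h_j$ be as in Theorem \ref{rsf}.

\subsubsection{The case of frequencies in $\{1\le|\xi_1|\le\kappa\}$}
Here $|\xi_2-a_j\xi_1|\le\kappa^{-A-2}$ on the support of $\widehat{h_j}$. Bernstein's inequality gives
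\[
\Vert(\partial_2-a_j\partial_1)h_j\Vert_{L^4}\lesssim\kappa^{-A-2}\Vert h_j\Vert_{L^4}.
\]
Divide $\R^2$ into strips $\Sigma=\R\times J$ with $|J|=L$. On each of them define
\[
\widetilde h_j:=u_j\circ\ell_j,\qquad u_j(t):=\frac1L\int_Jh_j(t-a_jy,y)\,dy .
\]
Since $Hh_j=h_j$, also $H\widetilde h_j=\widetilde h_j$. Summing Lemma \ref{ridge} over the strips, we see that (\ref{rsfest}) holds for the functions $\widetilde h_j$. Poincar\'e's inequality on the segments $\{(t-a_jy,y):y\in J\}$ gives
\[
\Vert h_j-\widetilde h_j\Vert_{L^4}\le L\Vert(\partial_2-a_j\partial_1)h_j\Vert_{L^4}\lesssim\kappa^{-1}\Vert h_j\Vert_{L^4}.
\]
As $\kappa\ge N$, it follows that $\sum_j\Vert h_j-\widetilde h_j\Vert_{L^4}\lesssim\Vert(\sum_j|h_j|^2)^{1/2}\Vert_{L^4}$. We may therefore replace $\widetilde h_j$ by $h_j$ on both sides of (\ref{rsfest}).

\subsubsection{The general case}
Let $h_{j,n}:=\Delta_nh_j$, $F_n:=\sum_jh_{j,n}$, and $G_n:=\sum_j|h_{j,n}|^2$. The previous case and a dilation show that
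\begin{equation}\label{diag}
\int|F_n|^4\lesssim N(\log N)^{10}\int G_n^2 .
\end{equation}
Suppose $n'\le n-3$. The frequencies of $h_{j',n'}$ satisfy $|\xi_1|\le\kappa^{n-2}$ and $|\xi_2|\le2\kappa^{n-2}$. Those of the product $h_{j',n'}h_{j,n}$ therefore satisfy
\[
|\xi_2/\xi_1-a_j|\le2\kappa^{-A-3}+6\kappa^{-2}<1/(2\kappa).
\]
For fixed $j',n',n$ these products are thus orthogonal in $L^2$. Since $|F_{n'}|^2\le NG_{n'}$,
\begin{equation}\label{offdiag}
\int|F_{n'}|^2|F_n|^2\le N\sum_{j'}\Big\Vert\sum_jh_{j',n'}h_{j,n}\Big\Vert_{L^2}^2=N\int G_{n'}G_n .
\end{equation}
We now apply (\ref{lp}) to $\sum_jh_j$. For $|n-n'|\le2$ we use the Cauchy--Schwarz inequality and (\ref{diag}), and for the other pairs we use (\ref{offdiag}). This gives
\[
\Big\Vert\sum_jh_j\Big\Vert_{L^4}^4\lesssim\sum_{n,n'}\int|F_n|^2|F_{n'}|^2\lesssim N(\log N)^{10}\int\Big(\sum_nG_n\Big)^2 .
\]
By (\ref{lp}) again, the last integral is $\lesssim\int\big(\sum_j|h_j|^2\big)^2$. This proves (\ref{rsfest}). \qed

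\end{document}
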